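\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage{booktabs}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\bA}{\boldsymbol{A}}
\newcommand{\bQ}{\boldsymbol{Q}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\bz}{\boldsymbol{z}}
\newcommand{\bd}{\boldsymbol{d}}
\newcommand{\be}{\boldsymbol{e}}
\newcommand{\bj}{\boldsymbol{j}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\tb}{{\bar t}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ln}[2]{\|#1\|_{L^{#2}}}
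\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\BP}{BP}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\polylog}{polylog}

\title{A Quasi-Polynomial Time Algorithm for Hypercontractive\\ $p\to q$ Norms of Non-Negative Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give a deterministic algorithm that computes the $2\to 4$ norm of a non-negative matrix with at most $N$ rows and columns to relative accuracy $\eps$ in time $2^{\polylog(N/\eps)}$. The same bound holds for every hypercontractive $p\to q$ norm for which $p/(p-1)$ and $q$ are distinct integers. When these integers are equal, we obtain a quasi-polynomial time approximation scheme. Earlier algorithms of comparable running time had additive error or lost a polynomial factor. Without non-negativity, computing the $2\to4$ norm to inverse polynomial accuracy is NP-hard.

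A maximizer defines a broadcast process on a tree, and belief propagation for this process can be run without knowing the maximizer. We prove an information inequality for two coupled copies of the process, and use it to show that a near-maximizer can be computed from polylogarithmically many column indices.
\end{abstract}

\section{Introduction}

For a real matrix $\bA$ and exponents $p,q\ge1$, let
\[
\|\bA\|_{p\to q}=\max_{\bx\ne 0}\frac{\|\bA\bx\|_q}{\|\bx\|_p}.
\]
This generalizes the largest singular value. For non-negative matrices and $p\ge q$, a change of variables makes the problem convex \cite{Ste05}, and it can be solved quickly \cite{BV11,OV26}. Pirazzini and Spielman \cite{PS26} recently solved it to accuracy $\eps$ in time $\widetilde O(s^{3/2}\log(1/\eps))$, where $s$ is the number of non-zero entries.

In the \emph{hypercontractive} regime $p<q$ the convexity is lost, and even a positive matrix can have many isolated maximizers. The most studied case is the $2\to4$ norm, which is tied to small-set expansion and to quantum separability. For general matrices it is NP-hard to compute to inverse polynomial accuracy \cite{BBH12}. Bhaskara and Vijayaraghavan \cite{BV11} left open the complexity of the hypercontractive regime for non-negative matrices, and suggested that it is related to Densest $k$-Subgraph. To our knowledge, the literature contains neither a hardness result nor a quasi-polynomial time constant factor approximation for this problem.

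We show that non-negativity makes the problem tractable in quasi-polynomial time whenever $q$ and the dual exponent $p^*=p/(p-1)$ are integers. This covers the $2\to q$ norm for every integer $q\ge3$.

\begin{theorem}\label{thm:main}
Fix $1<p<q<\infty$ such that $p^*$ and $q$ are integers. There is a deterministic algorithm that, given a non-negative matrix $\bA\in\R^{m\times n}$ with $m,n\le N$ and $0<\eps<1/2$, returns a non-zero vector $\bz$ with $\|\bA\bz\|_q\ge(1-\eps)\|\bA\|_{p\to q}\|\bz\|_p$. Its running time is
\begin{enumerate}[(a)]
\item $\exp\big((\log (N/\eps))^{O(1)}\big)$ if $p^*\ne q$, and
\item $\exp\big((\eps^{-1}\log 2N)^{O(1)}\big)$ if $p^*=q$.
\end{enumerate}
The constants in the exponents depend only on $p$ and $q$.
\end{theorem}

Part (a) is a high accuracy result, since the time stays quasi-polynomial when $\eps=1/\mathrm{poly}(N)$. So the NP-hardness result of \cite{BBH12} does not extend to non-negative matrices unless NP has quasi-polynomial time algorithms. Table~\ref{tab:comparison} compares the known algorithms for the $2\to4$ norm.

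We do not know how to handle non-integer $p^*$ or $q$, how to reach high accuracy when $p^*=q$, or whether polynomial time is possible. Our algorithms enumerate large lists and are not meant to be practical.

\begin{table}[ht]
\centering
\caption{Algorithms for the $2\to4$ norm of a non-negative $n\times n$ matrix with rows $\boldsymbol a_i$. Additive errors refer to the fourth power of the norm.}
\label{tab:comparison}
\begin{tabular}{lll}
\toprule
Algorithm & Guarantee & Runtime\\
\midrule
Exhaustive search & factor $1-\eps$ & $(1/\eps)^{O(n)}$\\
\cite{BKS14} & additive $\eps\,\|\sum_i (\boldsymbol a_i\boldsymbol a_i^\top)^{\otimes2}\|_{2\to2}$ & $n^{O(\eps^{-2}\log n)}$\\
\cite{BH15} & additive $\eps\,\|\bA\|_{2\to2}^2\|\bA\|_{2\to\infty}^2$ & $n^{O(\eps^{-2})}$\\
\cite{BGG17} & factor $O((n/k)^{1/8})$ & $n^{O(k)}$\\
\cite{HT26} & factor $n^{1/8}$ & $n^{O(1)}$\\
This work & factor $1-\eps$ & $2^{\polylog(n/\eps)}$\\
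\bottomrule
\end{tabular}
\end{table}

\subsection{Techniques and proof overview}

A maximizer $\bx$ defines a joint distribution on columns and rows, and hence a broadcast process on a tree whose vertices alternately have $p^*-1$ and $q-1$ children (Section~\ref{sec:broadcast}). The process depends on $\bx$, but belief propagation does not. From the states of the leaves, it computes the entrywise product of $\bx$ with the likelihood function of the root, using only $\bA$ (Lemma~\ref{lem:bp}). If the root is nearly independent of the leaves, then the likelihood is nearly constant and we have found $\bx$. A tree of depth $O(\log\log N)$ has polylogarithmically many leaves, so we can try all of their states.

We therefore need the information about the root to decay exponentially with the depth, at a rate that does not depend on $N$. Optimality of $\bx$ gives a strong data processing inequality on each edge, but its contraction is exactly cancelled by the branching of the tree. We get past this tie with an inequality for \emph{two} coupled copies of an edge (Lemma~\ref{lem:two}). It offers a range of ways to divide a cost between the two endpoints. When $p^*\ne q$, an uneven division gives exponential decay (Theorem~\ref{thm:decay}).

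In Section~\ref{sec:pointwise} we turn small mutual information into a pointwise bound on the likelihood. This puts us close to $\bx$ in every coordinate. From there, the linearized power method is a dense kernel, so a sparse correction halves the error. Enumerating the corrections proves part (a) (Section~\ref{sec:high}).

When $p^*=q$ our bound for the full tree is still a tie. However, the same inequality shows that the root becomes independent of the leaves once a suitably chosen, vanishing fraction of them is hidden. We can then fix the other leaves once and reuse them. This lets us simulate a tree of polylogarithmic depth with a program of polylogarithmic length. A potential function shows that some vector computed along the way is near-optimal, which proves part (b) (Section~\ref{sec:dual}).

\subsection{Related work}

The nonlinear power method is due to Boyd \cite{Boy74}. Gautier, Hein and Tudisco \cite{GHT20} showed that it also converges for some $p<q$ on matrices with a small enough Birkhoff contraction ratio. Polynomial factor approximations for general matrices appear in \cite{Ste05,BGG17,HT26}, additive approximations in \cite{BBH12,BH15,ABH26}, and further hardness results in \cite{BGG19}. The closest algorithmic result to ours is that of Barak, Kelner and Steurer \cite{BKS14}, who maximize polynomials with non-negative coefficients up to an additive error. That error can exceed the optimum by a polynomial factor.

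\medskip

Several of our ingredients are known. Galanis, \v{S}tefankovi\v{c} and Vigoda \cite{GSV15} connected induced matrix norms with fixed points of belief propagation, and used this to analyze two copies of a spin system on a random regular bipartite graph. The entropic form of hypercontractivity comes from \cite{AG76,CCE09,Nai14}, and data processing criteria for non-reconstruction on trees appear in \cite{GP20}. Conditionally independent copies are a standard source of information inequalities \cite{ZY98}. The quantity bounded in Theorem~\ref{thm:leak} is the exponential of the maximal leakage \cite{IWK20}. Guessing the leaves of a small tree recalls the Densest $k$-Subgraph algorithm of \cite{BCC10}, and our sparse corrections use the sampling argument of \cite{LMM03}.

\section{Preliminaries}

\subsection{Notation}

Matrices and vectors are in boldface, $\be_j$ is a standard basis vector, and $\circ$ is the entrywise product. Powers, logarithms and exponentials of vectors are taken entrywise, and logarithms are natural. We write $\|\bz\|_r$ for the usual norm of a vector. For a function $f$ on a finite set with a probability measure $\mu$, we write $\E_\mu f$ for its mean and $\Ln{f}{r}=(\E_\mu|f|^r)^{1/r}$. By H\"older's inequality, $s\mapsto\Ln{f}{1/s}$ is log-convex on $[0,1]$. So is any finite sum of such functions.

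Constants in $O(\cdot)$ may depend on $p$ and $q$. Running times count arithmetic operations and evaluations of $\exp$ and $\log$. We comment on finite precision at the end of Section~\ref{sec:dual}.

\subsection{Information theory background}

All random variables take finitely many values. We use $H$, $I$ and $\KL$ for entropy, mutual information and relative entropy, and write $XY$ for the pair $(X,Y)$. Besides the chain rule and the subadditivity of entropy, we use three standard facts.
\begin{itemize}
\item (Gibbs) For $\phi\ge0$, we have $\E_{\pi'}\log\phi\le\KL(\pi'\|\pi)+\log\E_\pi\phi$.
\item (Pinsker) The total variation distance between $\pi'$ and $\pi$ is at most $\sqrt{\KL(\pi'\|\pi)/2}$.
\item (Hoeffding) The average of $M$ independent variables with values in an interval of length $\ell$ exceeds its mean by $\tau$ or more with probability at most $e^{-2M\tau^2/\ell^2}$.
\end{itemize}

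\section{A probabilistic formulation of non-negative matrix norm}\label{sec:broadcast}

We may assume $\bA\neq0$. Scale $\bA$ so that its largest entry is $1$, which makes its norm at least $1$, and add $\eps/N$ to every entry. The all-ones matrix has norm $m^{1/q}n^{1/p^*}\le N$, so this changes every ratio $\|\bA\bz\|_q/\|\bz\|_p$ by at most $\eps$. It therefore suffices to find a $(1-O(\eps))$ approximation for the new matrix, which we call $\bA$ from now on. Set
\[
\lambda=\|\bA\|_{p\to q},\qquad R=2N/\eps,\qquad L=(p^*+q)\log R .
\]
The entries of $\bA$ are within a factor $R$ of each other. Hence so are the entries of $\bA\bz$, or of $\bA^\top\bz$, for any non-zero $\bz\ge0$.

We say that columns have \emph{type} $0$ and rows have type $1$, and write $\tb=1-t$. Let $\bA_0=\bA$ and $\bA_1=\bA^\top$, and define
\[
d_0=p^*,\quad d_1=q,\quad b_t=d_t-1,\quad a_t=\frac{b_t}{d_t},\quad \rho_t=\frac1{a_td_\tb},\quad B=b_0b_1 .
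\]
Thus $a_0=1/p$ and $a_1=1/q^*$. The integers $d_0,d_1$ are at least $2$ and, since $p<q$, not both equal to $2$. It follows that
\begin{equation}\label{eq:constants}
B\ge2,\qquad \rho_0\rho_1=1/B,\qquad \rho_t\le 3/4,\qquad a_0a_1\ge1/3 .
\end{equation}

Fix non-negative vectors with $\|\bx_0\|_p=\|\bx_1\|_{q^*}=1$ and $\bx_1^\top\bA\bx_0=\lambda$. The equality case of H\"older's inequality gives
\begin{equation}\label{eq:fixed}
\bx_\tb=(\bA_t\bx_t/\lambda)^{b_\tb}\qquad\text{for } t=0,1 .
\end{equation}
So $\pi(j,i)=\bx_1(i)\bA(i,j)\bx_0(j)/\lambda$ is a probability distribution, and its marginals are
\[
\mu_t=\bx_t^{1/a_t}=(\bA_\tb\bx_\tb/\lambda)^{d_t}.
\]
Every entry of $\mu_t$ is at least $R^{-d_t}/N\ge e^{-L}$. Norms of functions of type $t$ are taken with respect to $\mu_t$. For such a function $f$, let
\[
Pf=\frac{\bA_t(\bx_t\circ f)}{\bA_t\bx_t}.
\]
This is the conditional expectation of $f$ under $\pi$, given the coordinate of type $\tb$.

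\begin{lemma}\label{lem:hyper}
For every non-zero $f\ge0$ of type $t$,
\begin{equation}\label{eq:hyper}
\frac{\Ln{Pf}{d_\tb}}{\Ln{f}{1/a_t}}=\frac{\|\bA_t(\bx_t\circ f)\|_{d_\tb}}{\lambda\,\|\bx_t\circ f\|_{1/a_t}}\le1 .
\end{equation}
Moreover, if $(X_0,X_1)\sim\pi$ and $W$ is any jointly distributed random variable, then
\begin{equation}\label{eq:entropic}
I(W;X_0X_1)\ge a_0I(W;X_0)+a_1I(W;X_1).
\end{equation}
\end{lemma}
\begin{proof}
The identity in \eqref{eq:hyper} follows from the two formulas for $\mu_t$. The inequality holds because $\|\bA^\top\|_{q^*\to p^*}=\|\bA\|_{p\to q}=\lambda$.

Let $\pi'$ be a distribution with marginals $\pi'_0,\pi'_1$, and let $f_t=(\pi'_t/\mu_t)^{a_t}$. Then $\Ln{f_t}{1/a_t}=1$, so $\E_\pi f_0f_1\le1$ by H\"older's inequality and \eqref{eq:hyper}. Gibbs' inequality with $\phi=f_0f_1$ gives
\[
\KL(\pi'\|\pi)\ge a_0\KL(\pi'_0\|\mu_0)+a_1\KL(\pi'_1\|\mu_1).
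\]
Apply this to the law of $(X_0,X_1)$ given $W$, and average over $W$.
\end{proof}

Let $\cT_k$ be the tree of height $2k$ whose root $o$ has type $0$, and in which every internal vertex of type $t$ has $b_t$ children of type $\tb$. It has $B^k$ leaves, all of type $0$. For a vertex $v$ of type $t$ we write $d_v=d_t$. The \emph{broadcast process} gives each vertex a state $X_v$. The state of the root has law $\mu_0$, and the states of the children of a vertex are drawn independently from the conditional law of $\pi$ given the state of that vertex. So the two states on any edge have law $\pi$.

A \emph{channel} is a finite family $\cW=(f_u)$ of non-negative functions on the columns with $\sum_uf_u=1$. On input $j$ it outputs $u$ with probability $f_u(j)$. We ignore outputs with $f_u=0$. The \emph{message} of the output $u$ is the vector $\bx_0\circ f_u$, considered up to a positive scalar. The \emph{identity} channel reveals its input, and its messages are the vectors $\be_j$. The \emph{trivial} channel has a single output.

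Suppose each leaf is observed through some channel, independently given the states. Let $U_v$ be the tuple of outputs at the leaves below $v$. For a given value of $U_v$, let $f_v$ be its probability as a function of $X_v$. The message at a vertex $v$ of type $t$ is $\bz_v=\bx_t\circ f_v$. In particular, the whole tree is a channel with input $X_o$ and output $U_o$, which we call the \emph{root channel}.

\begin{lemma}\label{lem:bp}
If the children of $w$ have type $t$, then $\bz_w$ is a positive multiple of the entrywise product of the vectors $\bA_t\bz_v$ over the children $v$ of $w$.
\end{lemma}
\begin{proof}
The variables $U_v$ are independent given $X_w$, so $f_w=\prod_vPf_v$. There are $b_\tb$ factors, and by \eqref{eq:fixed} the denominator of this product is $\lambda^{b_\tb}\bx_\tb$.
\end{proof}

We write $\BP_k(\cdot)$ for the map from the $B^k$ leaf messages to the root message given by this recursion. It uses only $\bA$. This is where we need the exponents to be integers.

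\section{Decay of information using two copies}\label{sec:decay}

The goal of this section is the following theorem.

\begin{theorem}\label{thm:decay}
For every $0<\delta<1$ there are $k=O(\log(L/\delta))$ and a set $F$ of at most $\delta B^k$ leaves of $\cT_k$ with the following property. If the leaves in $F$ are observed through the trivial channel and the others through arbitrary channels, then $I(U_o;X_o)\le\delta$. If $p^*\ne q$, then $F$ is empty.
\end{theorem}

\subsection{An inequality for one edge}

\begin{lemma}\label{lem:two}
Let $(X,Y)$ and $(X',Y')$ be arbitrarily coupled samples from $\pi$, where $X,X'$ have type $t$ and $Y,Y'$ have type $\tb$. Let $c=I(X;X')+I(Y;Y')-I(XY;X'Y')$. Then $c\le I(X;X')$, and
\begin{equation}\label{eq:two}
c\le\frac{\alpha}{d_t}I(X;X')+\frac{\alpha'}{d_\tb}I(Y;Y')
\end{equation}
for all $\alpha,\alpha'\in[0,1]$ with $\alpha a_\tb+\alpha'a_t=1$.
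\end{lemma}
\begin{proof}
The first claim holds because $I(XY;X'Y')\ge I(Y;Y')$. For the second, the chain rule gives
\begin{equation}\label{eq:chain}
I(XY;X'Y')\ge I(XY;X')+I(Y;Y'\mid X')=I(XY;X')+I(Y;X'Y')-I(Y;X').
\end{equation}
The term $I(XY;X')$ is at least $I(X;X')$. By \eqref{eq:entropic} with $W=X'$, it is also at least $a_tI(X;X')+a_\tb I(Y;X')$. Averaging these bounds with weights $1-\alpha$ and $\alpha$,
\[
I(XY;X')\ge(1-\alpha/d_t)\,I(X;X')+\alpha a_\tb\,I(Y;X').
\]
In the same way, applying \eqref{eq:entropic} to the pair $(X',Y')$ with $W=Y$,
\[
I(Y;X'Y')\ge(1-\alpha'/d_\tb)\,I(Y;Y')+\alpha' a_t\,I(Y;X').
\]
When we substitute these into \eqref{eq:chain}, the terms in $I(Y;X')$ cancel.
\end{proof}

We call $\alpha\in[\rho_\tb,1]$ a \emph{weight} for type $t$, and $\alpha'=(1-\alpha a_\tb)/a_t$ its \emph{partner}. These are exactly the pairs allowed in \eqref{eq:two}. The partner of $1$ is $\rho_t$, and the partner of $\rho_\tb$ is $1$.

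\subsection{A recursion on the tree}

Fix the channels at the leaves. Given $(U_o,X_o)$, draw a second copy $(X'_v)$ of all the states from their conditional law, independently of the first. Each copy has the same joint law with $U_o$, and $X'_o=X_o$. For a vertex $v$, and its parent $w$ if it has one, define
\begin{gather*}
\sigma_v=I(X_v;X'_v),\qquad g_v=\sigma_v-I(X_v;X'_v\mid U_v),\\
c_v=\sigma_v+\sigma_w-I(X_vX_w;X'_vX'_w).
\end{gather*}
Clearly $g_v\le\sigma_v\le\log N\le L$, and $g_v=0$ at a leaf with the trivial channel. At the root, $g_o=I(U_o;X_o)$. Lemma~\ref{lem:two} applies to $c_v$.

\begin{lemma}\label{lem:recursion}
For every internal vertex $w$, we have $g_w\le\sum_v(g_v-\sigma_v+c_v)$, where $v$ ranges over the children of $w$.
\end{lemma}
\begin{proof}
For any $U,Z,Z'$, let
\[
\Gamma(U;Z,Z')=I(Z;Z')-I(Z;Z'\mid U)=H(U)+H(U\mid ZZ')-H(U\mid Z)-H(U\mid Z').
\]
The variables $U_v$ are independent given $X_w$, and also independent given $X'_w$. So in $\Gamma(U_w;X_w,X'_w)$ the last two entropies are additive over the children, while the first two are subadditive. Thus
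\begin{equation}\label{eq:subadd}
g_w\le\sum_v\Gamma(U_v;X_w,X'_w).
\end{equation}

Fix a child $v$. Given $(U_o,X_o,X_w,X'_w)$, the states $X_v$ and $X'_v$ are independent. The law of the first depends only on $(U_v,X_w)$, and the law of the second only on $(U_v,X'_w)$. Therefore
\[
I(X_w;X'_w\mid U_v)=I(X_vX_w;X'_vX'_w\mid U_v)=I(X_vX_w;X'_vX'_w)-\Gamma(U_v;X_vX_w,X'_vX'_w).
\]
The Markov property gives $H(U_v\mid X_vX_w)=H(U_v\mid X_v)$, and likewise for the second copy. Since conditioning reduces entropy, $\Gamma(U_v;X_vX_w,X'_vX'_w)\le\Gamma(U_v;X_v,X'_v)=g_v$. Hence
\[
\Gamma(U_v;X_w,X'_w)\le\sigma_w-I(X_vX_w;X'_vX'_w)+g_v=g_v-\sigma_v+c_v,
\]
and the lemma follows from \eqref{eq:subadd}.
\end{proof}

Suppose each non-root vertex $v$ of $\cT_k$ is given a weight $\alpha_v$ for its type, with partner $\alpha'_v$. For an internal vertex $w$, let $D_w=d_w-\sum_v\alpha'_v$, where the sum is over its $d_w-1$ children. Note that $D_w\ge1$. Label the edge from $w$ to its child $v$ by $\alpha_v/D_w$. For a set $K$ of leaves, let $\omega(K)$ be the sum, over the leaves in $K$, of the product of the labels on the path from the root.

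\begin{lemma}\label{lem:weights}
View $\cT_{j+k}$ as $\cT_j$ with a copy of $\cT_k$ rooted at each leaf. Suppose that in each copy, all leaves outside $K$ have the trivial channel. Then
\[
I(U_o;X_o)\le L\big(B^{-j}+B^j\omega(K)\big).
\]
\end{lemma}
\begin{proof}
We first work inside one copy of $\cT_k$, whose root we give weight $1$. Let $\omega_v$ be defined like $\omega(K)$, but for the subtree rooted at $v$. We claim that
\begin{equation}\label{eq:lower}
g_v\le(1-\alpha_v/d_v)\,\sigma_v+\alpha_vL\,\omega_v .
\end{equation}
This holds at leaves in $K$, where $\omega_v=1$ and $g_v\le\sigma_v\le L$, and at the other leaves, where $g_v=0$. If it holds at the children of $w$, then Lemma~\ref{lem:recursion} and \eqref{eq:two} give
\[
g_w\le\sum_v\Big(\frac{\alpha'_v}{d_w}\sigma_w+\alpha_vL\,\omega_v\Big)=(1-D_w/d_w)\,\sigma_w+D_wL\,\omega_w .
\]
Averaging this with $g_w\le\sigma_w$, with coefficients $\alpha_w/D_w$ and $1-\alpha_w/D_w$, proves \eqref{eq:lower} at $w$. So every leaf $v$ of $\cT_j$ satisfies $g_v\le a_0\sigma_v+L\,\omega(K)$.

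We now move up through $\cT_j$. Suppose the children $v$ of $w$ have type $t$ and satisfy $g_v\le\theta\sigma_v+M$, with $0\le\theta\le a_t$. Average the bound $c_v\le\sigma_v$ and the bound \eqref{eq:two} for $(\alpha,\alpha')=(1,\rho_t)$, with coefficients $1-\theta/a_t$ and $\theta/a_t$. This gives $c_v\le(1-\theta)\sigma_v+\theta\rho_t^2\sigma_w$. By Lemma~\ref{lem:recursion},
\[
g_w\le b_\tb\rho_t^2\theta\,\sigma_w+b_\tb M .
\]
The new coefficient is at most $b_\tb\rho_t^2a_t=a_\tb\rho_t\le a_\tb$, so we can repeat the argument. Over two levels, $\theta$ is multiplied by $B\rho_0^2\rho_1^2=1/B$ and $M$ is multiplied by $B$. Hence $g_o\le B^{-j}\sigma_o+B^jL\,\omega(K)$.
\end{proof}

\subsection{Choosing the weights}

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
We will find a constant $\kappa<1$ and, for every $k$, weights and a set $K$ of leaves of $\cT_k$ such that $\omega(K)\le\kappa^k$ and at most a $\kappa^k$ fraction of the leaves lie outside $K$. This suffices. Take the least $j$ with $LB^{-j}\le\delta/2$ and then the least $k$ with $LB^j\kappa^k\le\delta/2$. Apply Lemma~\ref{lem:weights} to $\cT_{j+k}$, with $F$ the set of leaves outside the copies of $K$.

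\emph{The case $p^*\ne q$.} Let $K$ contain all the leaves, and let $t$ be the type with $d_t<d_\tb$. Give weight $1$ to the vertices of type $t$ and weight $\rho_t$ to those of type $\tb$. The partners are $\rho_t$ and $1$, respectively. An edge from a parent of type $t$ has label $\rho_t$, and an edge from a parent of type $\tb$ has label $1/(d_\tb-b_\tb\rho_t)$. So $\omega(K)=\kappa^k$, where
\[
\kappa=\frac{b_tb_\tb\,\rho_t}{d_\tb-b_\tb\,\rho_t}.
\]
Since $\rho_t=d_t/(b_td_\tb)$, the inequality $\kappa<1$ is equivalent to $d_t^2/b_t<d_\tb^2/b_\tb$. This holds because $d^2/(d-1)$ is strictly increasing for $d\ge2$. For the $2\to4$ norm, $\kappa=3/5$.

\emph{The case $p^*=q$.} Write $d=d_0=d_1$ and $b=d-1\ge2$. Weights lie in $[1/b,1]$ and satisfy $\alpha+\alpha'=d/b$, so $D_w=\sum_v\alpha_v$. The labels below each vertex therefore sum to $1$, and $\omega$ is a probability distribution on the leaves. Give weight $1$ to the first child of every vertex and weight $1/b$ to the others. On the path to a leaf drawn from $\omega$, each step goes to a first child independently with probability $b/(2b-1)$. For a uniformly random leaf this probability is $1/b$, which is smaller by at least $1/6$. Let $K$ be the set of leaves for which less than a $1/b+1/12$ fraction of the $2k$ steps go to a first child. By Hoeffding's inequality, both $\omega(K)$ and the fraction of leaves outside $K$ are at most $e^{-k/36}$.
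\end{proof}

\section{From mutual information to pointwise bounds}\label{sec:pointwise}

A likelihood function can have tall spikes even when the mutual information is small. We remove them with $O(\log L)$ more levels of the tree. Let $k_*$ be the least integer with $2(3/4)^{k_*}L\le1$, and let
\[
\gamma=B^{k_*}=L^{O(1)}.
\]

\begin{lemma}\label{lem:smooth}
Let $(h_u)$ be a finite family of non-negative functions on the columns, and let $h=\sum_uh_u$. Let $S$ be a set of leaves of $\cT_{k_*}$, and let $\eta>0$ satisfy $\E\prod_{l\in S'}h(X_l)\le\eta^{|S'|}$ for all $S'\subseteq S$. Then
\[
\sum_{(u_l)_{l\in S}}\ \max_j\ \E\Big[\prod_{l\in S}h_{u_l}(X_l)\ \Big|\ X_o=j\Big]\le(e\eta)^{|S|}.
\]
\end{lemma}
\begin{proof}
We may assume $h\ne0$ and $S\ne\emptyset$. Let $S_v$ be the part of $S$ below $v$, and consider only vertices with $S_v\ne\emptyset$. For $u=(u_l)_{l\in S_v}$, let $J_{v,u}=\E[\prod_{l\in S_v}h_{u_l}(X_l)\mid X_v]$, viewed as a function of $X_v$. For $s\in[0,1]$, define
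\[
\phi_v(s)=\log\Big(\eta^{-|S_v|}\sum_u\Ln{J_{v,u}}{1/s}\Big),\qquad
\widehat\phi_v(s)=\log\Big(\eta^{-|S_v|}\sum_u\Ln{PJ_{v,u}}{1/s}\Big).
\]
Both functions are convex and non-increasing, and by hypothesis they are at most $0$ at $s=1$. Since $\mu_t\ge e^{-L}$, we have $\phi_v(0)\le sL+\phi_v(s)$. In particular $\phi_v\le L$.

We prove by induction on the height $\mathrm{ht}(v)$ that for $0<s\le1$,
\[
\phi_v(s)\le\Psi_v/s,\qquad\text{where }\Psi_v=(3/4)^{\mathrm{ht}(v)}|S_v|^2L .
\]
This is clear at the leaves. Suppose it holds at a vertex $v$ of type $t$, and let $s_0=1/d_\tb$. For $r\ge1$, Jensen's inequality gives $(Pf)^r\le P(f^r)$, so \eqref{eq:hyper} implies $\Ln{Pf}{rd_\tb}\le\Ln{f}{r/a_t}$. Taking $r=s_0/s$ shows that
\[
\widehat\phi_v(s)\le\phi_v(s/\rho_t)\le\rho_t\Psi_v/s\qquad\text{for } s\le s_0 .
\]
In particular $\widehat\phi_v(s_0)\le\Psi_v/a_t$. Convexity and $\widehat\phi_v(1)\le0$ then give
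\[
\widehat\phi_v(s)\le\frac{1-s}{a_\tb}\cdot\frac{\Psi_v}{a_t}\le\frac{\Psi_v}{4a_0a_1s}\qquad\text{for } s\ge s_0 .
\]
By \eqref{eq:constants}, $\widehat\phi_v(s)\le\frac34\Psi_v/s$ in both ranges. At the parent $w$, the function $J_{w,u}$ is the product of the corresponding functions $PJ_{v,\cdot}$ of its children. H\"older's inequality with $s_v=s|S_v|/|S_w|$ gives $\phi_w(s)\le\sum_v\widehat\phi_v(s_v)\le\Psi_w/s$, which completes the induction.

At the root, let $s=(3/4)^{k_*}|S|$. If $s\le1$, then $\phi_o(0)\le sL+\Psi_o/s=2sL$. If $s>1$, then $\phi_o(0)\le L\le2sL$. The lemma follows because $2sL\le|S|$.
\end{proof}

Let $\bQ(j,j')=\Pr[X_l=j'\mid X_o=j]$ for a leaf $l$ of $\cT_{k_*}$. Applying the lemma to a single leaf and the indicator function of $j'$ shows that
\begin{equation}\label{eq:dense}
\bQ(j,j')\le e\,\mu_0(j')\qquad\text{for all } j,j'.
\end{equation}

\begin{theorem}\label{thm:leak}
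For every $0<\delta<1$ there are $k=O(\log(L/\delta))$ and a set $F$ of at most $\delta B^k$ leaves of $\cT_k$ with the following property. If the leaves in $F$ are observed through the trivial channel and the others through any one channel $\cW$, then
\[
\sum_u\max_j\Pr[U_o=u\mid X_o=j]\le1+\delta .
\]
If $p^*\ne q$, then $F$ is empty.
\end{theorem}
\begin{proof}
Let $\eta=\delta/(2e\gamma)$. Attach to each leaf of $\cT_{k_*}$ the tree of Theorem~\ref{thm:decay} with parameter $\eta^4$, and let $F$ be the union of the corresponding sets. Each leaf of $\cT_{k_*}$ is now observed through the same channel $(f_u)$, whose input and output have mutual information at most $\eta^4$.

Let $\bar f_u=\E_{\mu_0}f_u$ and $h_u=\max(f_u-\bar f_u,0)$. The sum $h(j)=\sum_uh_u(j)$ is a total variation distance, so $h\le1$, and the inequalities of Pinsker and Jensen give $\E_{\mu_0}h\le\eta^2$. As $p\le2$, we get $\Ln{h}{p}\le\Ln{h}{2}\le\eta$. Now let $S'$ be any set of leaves of $\cT_{k_*}$. For a vertex $v$ of type $t$, induction on the height shows that
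\[
\Big\|\E\Big[\prod_{l\in S'_v}h(X_l)\ \Big|\ X_v\Big]\Big\|_{L^{1/a_t}}\le\eta^{|S'_v|}.
\]
Indeed, by \eqref{eq:hyper} the $b_t$ factors coming from the children are bounded in $L^{d_t}$, and H\"older's inequality bounds their product in $L^{d_t/b_t}$. So the hypothesis of Lemma~\ref{lem:smooth} holds for every $S$.

Bound $f_u\le\bar f_u+h_u$ at each of the $\gamma$ leaves and expand the product, letting $S$ be the set of leaves where we take $h_u$. Since $\sum_u\bar f_u=1$, Lemma~\ref{lem:smooth} bounds the sum in the theorem by
\[
\sum_S(e\eta)^{|S|}=(1+e\eta)^\gamma\le e^{\delta/2}\le1+\delta .\qedhere
\]
\end{proof}

\section{A high accuracy algorithm for \texorpdfstring{$p^*\ne q$}{p* != q}}\label{sec:high}

Let $T(\bz)=(\bA^\top(\bA\bz)^{b_1})^{b_0}$ be the power method, and let $G(\by)=\log T^{k_*}(e^{\by})$ be its $k_*$-th iterate in logarithmic coordinates. Each coordinate of $G$ is convex and non-decreasing, being built by composing such functions, and $G(\by+c\one)=G(\by)+\gamma c\one$.

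The Jacobian of $\by\mapsto\log(\bA_te^{\by})$ is the stochastic matrix with entries $\bA_t(i,j)e^{\by(j)}/(\bA_te^{\by})(i)$. So $G'(\by)=\gamma\bQ_{\by}$, where $\bQ_{\by}$ is a product of $2k_*$ stochastic matrices. Let $\by^*=\log\bx_0$. By \eqref{eq:fixed}, $G(\by^*)-\by^*$ is a constant vector and $\bQ_{\by^*}=\bQ$. We measure progress by
\[
\dist(\by)=\min_{c\in\R}\|\by-\by^*-c\one\|_\infty .
\]
Set $r_0=1/(200k_*\gamma^2)$ and $M=\lceil1152\gamma^2L\rceil$. For $r>0$, let $\cN(r)$ be the set of vectors $\sum_{i=1}^Mc_i\be_{j_i}$ in which each $c_i$ is an integer multiple of $r/(8\gamma M)$ with $|c_i|\le re^L/M$.

\begin{algorithm}[ht]
\caption{\textsc{pqNormList}}\label{alg:list}
\SetKwInOut{Input}{Input}
\SetKwInOut{Output}{Output}
\Input{Matrix $\bA$ preprocessed as in Section~\ref{sec:broadcast}, accuracy $\eps$, exponents with $p^*\ne q$.}
\Output{Vector $\bz$ with $\|\bA\bz\|_q\ge e^{-2\eps}\lambda\|\bz\|_p$.}
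Let $k$ be given by Theorem~\ref{thm:leak} for $\delta=r_0/(9\gamma L)$, and let $\ell=\lceil\log_2(1/\eps)\rceil$\;
$\cL_0=\{G(\log\BP_k(\be_{j_1},\dots,\be_{j_{B^k}})) : 1\le j_1,\dots,j_{B^k}\le n\}$\;
\For{$i=0,\dots,\ell-1$}{
$\cL_{i+1}=\{G(\by)+G'(\by)\bxi:\by\in\cL_i,\ \bxi\in\cN(2^{-i}r_0)\}$\;
}
\Return{the vector $\bz=e^{\by}$, $\by\in\cL_\ell$, that maximizes $\|\bA\bz\|_q/\|\bz\|_p$}\;
\end{algorithm}

\subsection{Initialization}

\begin{lemma}\label{lem:init}
Some $\by\in\cL_0$ has $\dist(\by)\le r_0$.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:leak} with the identity channel at every leaf. Since $\sum_u\Pr[U_o=u]=1$, the likelihood of some output has maximum at most $1+\delta$ times its mean. Let $f$ be this likelihood divided by its maximum, so that $f\le1$ and $\E_{\mu_0}(1-f)\le\delta$. By Lemma~\ref{lem:bp}, $\bx_0\circ f$ is a multiple of one of the vectors $\BP_k(\cdot)$ in line 2. Up to a constant vector, then, $\cL_0$ contains $G(\by^*+\log f)$.

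Both $\bx_0$ and $\bx_0\circ f$ are products of $b_0$ vectors of the form $\bA^\top\bz$ with $\bz\ge0$. So $f\ge R^{-2b_0}\ge e^{-2L}$. On $[e^{-2L},1]$, convexity gives $-\log f\le3L(1-f)$. With \eqref{eq:dense}, this shows that $\bQ\log f\ge-9L\delta\one$. As $G$ is monotone and convex,
\[
G(\by^*)\ge G(\by^*+\log f)\ge G(\by^*)+\gamma\bQ\log f\ge G(\by^*)-r_0\one .\qedhere
\]
\end{proof}

\subsection{Refinement}

\begin{lemma}\label{lem:refine}
If $\dist(\by)\le r\le r_0$, then some $\bxi\in\cN(r)$ satisfies $\dist(G(\by)+G'(\by)\bxi)\le r/2$.
\end{lemma}
\begin{proof}
Adding a constant to $\by$ changes $G(\by)$ by a constant and does not change $G'(\by)$. So we may assume that $\bd=\by^*-\by$ has $\|\bd\|_\infty\le r$.

Let $\by'$ lie on the segment from $\by$ to $\by^*$. By monotonicity and homogeneity, every intermediate vector in the computation of $T^{k_*}(e^{\by'})$ is within a factor $e^{\gamma r}$ of its counterpart for $\by^*$. The entries of each stochastic factor of $\bQ_{\by'}$ thus change by a factor of at most $e^{2\gamma r}$. So the entries of $\bQ_{\by'}$ are within a factor $e^\zeta$ of those of $\bQ$, where $\zeta=4k_*\gamma r\le1/(50\gamma)$. It follows that $\|\bQ_{\by'}-\bQ_{\by}\|_{\infty\to\infty}\le4\zeta\le1/(8\gamma)$. Integrating along the segment,
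\begin{equation}\label{eq:linearize}
\|G(\by^*)-G(\by)-\gamma\bQ_{\by}\bd\|_\infty\le r/8 .
\end{equation}

Draw $j_1,\dots,j_M$ independently from $\mu_0$, and let
\[
\widetilde\bxi=\frac1M\sum_{i=1}^M\frac{\bd(j_i)}{\mu_0(j_i)}\be_{j_i}.
\]
Each coordinate of $\bQ_{\by}\widetilde\bxi$ is an average of $M$ independent terms whose mean is the corresponding coordinate of $\bQ_{\by}\bd$. By \eqref{eq:dense}, the terms are at most $e^{1+\zeta}r\le3r$ in absolute value. By Hoeffding's inequality, a given coordinate is off by more than $r/(8\gamma)$ with probability at most $2e^{-L}<1/n$. So some outcome has $\gamma\|\bQ_{\by}(\widetilde\bxi-\bd)\|_\infty\le r/8$.

Round each of the $M$ coefficients of $\widetilde\bxi$ toward zero to a multiple of $r/(8\gamma M)$. This gives $\bxi\in\cN(r)$ with $\gamma\|\bQ_{\by}(\bxi-\widetilde\bxi)\|_\infty\le r/8$. Together with \eqref{eq:linearize}, the vector $G(\by)+\gamma\bQ_{\by}\bxi$ is within $3r/8$ of $G(\by^*)$ in every coordinate.
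\end{proof}

\section{Reusing leaves when \texorpdfstring{$p^*=q$}{p* = q}}\label{sec:dual}

When $p^*=q$, the set $F$ in Theorem~\ref{thm:leak} is not empty. The message of the trivial channel is the unknown vector $\bx_0$, so we cannot run belief propagation with these leaves hidden. Instead we build a sequence of channels whose messages we can compute, and show that one of them has a near-optimal message.

\subsection{A potential function}

For a non-zero $f\ge0$ of type $t$, let $\psi(f)=\log(\Ln{f}{1/a_t}/\Ln{f}{1})$, which lies in $[0,L]$. For a channel $\cW=(f_u)$, let $U$ be its output on an input drawn from $\mu_0$, and let $\bz_U$ be the message. Define the \emph{potential} and the \emph{loss}
\[
\psi(\cW)=\E\,\psi(f_U),\qquad \Delta(\cW)=\E\log\frac{\lambda\|\bz_U\|_p}{\|\bA\bz_U\|_q}.
\]
By \eqref{eq:hyper},
\begin{equation}\label{eq:loss}
\psi(\cW)-\Delta(\cW)=\E\log\frac{\Ln{Pf_U}{q}}{\Ln{f_U}{1}}\in[0,L].
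\end{equation}

\begin{lemma}\label{lem:potential}
Let $k\ge1$, and observe each leaf $l$ of $\cT_k$ through a channel $\cW_l$. Then the potential of the root channel is at most the average of $\psi(\cW_l)-\Delta(\cW_l)$ over the leaves.
\end{lemma}
\begin{proof}
Let $w$ be an internal vertex of type $t$, and write $d=d_t$, $b=b_t$ and $\mu=\mu_t$. For each child $v$, let $h_v=Pf_v/\Ln{f_v}{1}$. This is the density of $X_w$ given $U_v$ with respect to $\mu$. We claim that
\begin{equation}\label{eq:step}
\E\,\psi(f_w)\le\frac1b\sum_v\E\log\Ln{h_v}{d}.
\end{equation}
The lemma follows by induction, because $\log\Ln{h_v}{d}\le\psi(f_v)$ by \eqref{eq:hyper}, and at a leaf its expectation is given by \eqref{eq:loss}.

The density of $X_w$ given $U_w$ is $\prod_vh_v/Z$, where $Z=\E_\mu\prod_vh_v$. Since $1/a_t=d/b=1+1/b$, H\"older's inequality gives
\[
\frac db\,\psi(f_w)=\log\E\Big[\prod_vh_v(X_w)^{1/b}\ \Big|\ U_w\Big]-\frac{\log Z}b
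\le\frac1b\sum_v\log\E[h_v(X_w)\mid U_w]-\frac{\log Z}b .
\]
The number $Z$ is the ratio of the joint probability of the outputs $U_v$ to the product of their probabilities, so $\E\log Z\ge0$. By Jensen's inequality conditioned on $U_v$,
\[
\E\log\E[h_v(X_w)\mid U_w]\le\E\log\E[h_v(X_w)\mid U_v]=\E\log\E_\mu h_v^2 .
\]
Finally, Jensen's inequality for the probability measure $h_v\mu$ gives $\E_\mu h_v^2\le(\E_\mu h_v^{d})^{1/b}=\Ln{h_v}{d}^{d/b}$. This proves \eqref{eq:step}.
\end{proof}

Stacking about $L/\eps$ levels would thus produce a message with loss at most $\eps$, but such a tree has too many leaves to enumerate. The next step avoids this growth.

\subsection{The algorithm}

A \emph{program} is a sequence of vectors in which each one is a standard basis vector of $\R^n$, the product of $\bA$ or $\bA^\top$ with an earlier vector, or the entrywise product of two earlier vectors. A channel has \emph{cost} $(S,s)$ if there is one program of length at most $S$ such that, for every output, appending at most $s$ vectors to it produces the message of that output.

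Let $k$ and $F$ be given by Theorem~\ref{thm:leak} for $\delta=\eps/(4L)$. Let $s$ be three times the number of vertices of $\cT_k$, so that $s=(L/\eps)^{O(1)}$. The identity channel has cost $(0,s)$.

\begin{lemma}\label{lem:reuse}
For every channel $\cW$ of cost $(S,s)$, there is a channel $\cW'$ of cost $(S+s^2,s)$ with
\[
\psi(\cW')\le\psi(\cW)-\Delta(\cW)+\eps/2 .
\]
\end{lemma}
\begin{proof}
Observe the leaves in $F$ through the identity channel and the other leaves through $\cW$. Write the outputs of the root channel as pairs $(u,\bj)$, where $\bj$ lists the states of the leaves in $F$, and let $f_{u,\bj}$ be their likelihoods. Let $\psi_o$ be the potential of this channel. By Lemma~\ref{lem:potential} and \eqref{eq:loss},
\[
\psi_o\le\psi(\cW)-\Delta(\cW)+\delta L .
\]
Let $f_u=\sum_{\bj}f_{u,\bj}$ and $\Lambda_u=\max_jf_u(j)$. The function $f_u$ is the likelihood of $u$ when the leaves in $F$ are hidden. So Theorem~\ref{thm:leak} shows that $\Lambda=\sum_u\Lambda_u$ lies in $[1,1+\delta]$.

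For each $u$ with $\Lambda_u>0$, define a channel $\cW_u$ as follows. On input $j$, it outputs $\bj$ with probability $f_{u,\bj}(j)/\Lambda_u$. With the remaining probability $1-f_u(j)/\Lambda_u$, it outputs a special symbol that reveals $j$. As $\psi$ is invariant under scaling and is at most $L$,
\[
\sum_u\frac{\Lambda_u}{\Lambda}\,\psi(\cW_u)\le\frac1\Lambda\Big(\psi_o+L\sum_u(\Lambda_u-\E_{\mu_0}f_u)\Big)=\frac{\psi_o+L(\Lambda-1)}{\Lambda}\le\psi_o+\delta L .
\]
So some $\cW'=\cW_u$ has the required potential.

To bound its cost, take the program for $\cW$ and append, for each leaf outside $F$, the at most $s$ vectors that produce the message of the output that $u$ assigns to that leaf. There are at most $s$ such leaves, so the new program has length at most $S+s^2$. By Lemma~\ref{lem:bp}, the message of an output $\bj$ of $\cW'$ is obtained by applying $\BP_k$ to these fixed messages and to standard basis vectors at the leaves in $F$. This takes at most $s$ more vectors. The message of a special symbol is a standard basis vector.
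\end{proof}

\begin{algorithm}[ht]
\caption{\textsc{pqNormPrograms}}\label{alg:programs}
\SetKwInOut{Input}{Input}
\SetKwInOut{Output}{Output}
\Input{Matrix $\bA$ preprocessed as in Section~\ref{sec:broadcast}, accuracy $\eps$, exponents with $p^*=q$.}
\Output{Vector $\bz$ with $\|\bA\bz\|_q\ge e^{-\eps}\lambda\|\bz\|_p$.}
Evaluate every program of length at most $S_{\max}=2Ls^2/\eps+s$\;
\Return{the non-zero vector $\bz\in\R^n$ in these programs that maximizes $\|\bA\bz\|_q/\|\bz\|_p$}\;
\end{algorithm}

It remains to put the pieces together.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Preprocess $\bA$ as in Section~\ref{sec:broadcast}, and recall that $L=O(\log(N/\eps))$. In both cases we obtain a $(1-O(\eps))$ approximation, and the theorem follows by rescaling $\eps$.

(a) Run Algorithm~\ref{alg:list}. By Lemmas~\ref{lem:init} and~\ref{lem:refine}, the list $\cL_i$ contains a vector with $\dist(\by)\le2^{-i}r_0$. So $\cL_\ell$ contains a vector $\by$ for which $e^{\by}$ is entrywise within a factor $e^\eps$ of a multiple of $\bx_0$. Since $\bA$ is non-negative, its ratio is at least $e^{-2\eps}\lambda$.

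For the running time, $1/\delta=L^{O(1)}$, so $B^k=L^{O(1)}$ and $|\cL_0|\le n^{B^k}=\exp(L^{O(1)})$. Each of the $\ell=O(L)$ iterations multiplies the size of the list by at most $(n(16\gamma e^L+1))^M=\exp(L^{O(1)})$. Each element takes time polynomial in $N$ and $L$ to compute.

(b) Run Algorithm~\ref{alg:programs}. Let $\cW_0$ be the identity channel, and obtain $\cW_{i+1}$ from $\cW_i$ by Lemma~\ref{lem:reuse}. The potential lies in $[0,L]$, and it drops by more than $\eps/2$ whenever $\Delta(\cW_i)>\eps$. So $\Delta(\cW_i)\le\eps$ for some $i\le2L/\eps$. Some message $\bz$ of this channel has $\|\bA\bz\|_q\ge e^{-\eps}\lambda\|\bz\|_p$. As $\cW_i$ has cost $(is^2,s)$, this message appears in a program of length at most $S_{\max}$. There are $(nS_{\max})^{O(S_{\max})}=\exp((L/\eps)^{O(1)})$ such programs.
\end{proof}

Finite precision does not affect these bounds. Programs only add and multiply non-negative numbers, so relative errors grow by a constant factor per vector, apart from the rounding errors that the vector itself introduces. Floating point numbers with $O(S_{\max}+L)$ bits therefore suffice in Algorithm~\ref{alg:programs}. In Algorithm~\ref{alg:list}, the proof of Lemma~\ref{lem:refine} leaves room for an additive error of $r/8$ in each iteration, and $L^{O(1)}$ bits suffice.

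\end{document}
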